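\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{{\mathbf R}}
\newcommand{\Po}{{\mathcal P}}
\newcommand{\Xo}{{\mathcal X}}
\newcommand{\Qo}{{\mathcal Q}}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\wh}{\widehat}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\stmt}[2]{\bigskip\noindent{\bf #1. }{\it #2}\par\bigskip}
\newcommand{\fin}{\hfill$\Box$\par\bigskip}

\title{\bf On the symmetry of minimizers of higher order functionals in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the minimizers of $\int_{\R^3}|(-\Delta)^{s/2}u|^2+F(u)\,dx$ under one integral constraint are radial for all $s\le 3/2$. They may be vector-valued, and no cooperativity or regularity is required. We also prove that the ground states of $\Delta^2u+u=|u|^{p-2}u$ in $\R^3$ are radial for every $p>2$.

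\medskip
\noindent
{\bf AMS subject classifications. } 35A15, 35B06, 35J35, 35Q55, 35R11, 49Q22.
\end{abstract}

\section{Introduction and main results}

We consider variational problems of the following type:
\begin{equation}
\begin{array}{c}
\displaystyle \mbox{minimize } E(u):=\int_{\R^3}m(\xi)|\wh u(\xi)|^2\,d\xi+\int_{\R^3}F(u(x))\,dx\\[12pt]
\displaystyle \mbox{under the constraint } \int_{\R^3}G(u(x))\,dx=\la .
\end{array}
\tag{$\Po$}
\end{equation}
Here $u:\R^3\to\R^n$, and $\wh u$ is its unitary Fourier transform. The model symbol is $m(\xi)=|\xi|^{2s}$, and our interest is in the case $s>1$.

Such problems produce the solitary waves of equations with higher order dispersion. The best known example is the biharmonic Schr\"odinger equation \cite{FIP}, whose ground states solve
\begin{equation}\label{bnls}
\Delta^2u+u=|u|^{p-2}u .
\end{equation}
They determine the sharp constants in the Gagliardo--Nirenberg inequalities, and through these the thresholds for global existence. Their study reduces to an ordinary differential equation only if they are known to be radial.

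For $s\le1$ there is a general theory, based on reflections. O.~Lopes \cite{Lo} cut a minimizer by a hyperplane that bisects the constraint and reflected each half. M.~Mari\c s \cite{Ma} showed that this gives the symmetry of all $C^1$ minimizers of first order isotropic functionals, with no structural assumption on the nonlinearities; see \cite{BJM} for least energy solutions. Lopes and Mari\c s \cite{LM} treated $0<s<1$ and left open the case $s>1$. There the method breaks down. For $1<s<3/2$ reflection raises the mean energy of the two halves, and for $s\ge3/2$ it does not even preserve $H^s$. Schwarz symmetrization and the maximum principle fail as well.

As far as we know, the results available for $s>1$ rely on a special structure. Certain equations factor into cooperative second order systems. This is the case for $\Delta^2u-\beta\Delta u+u=|u|^{p-2}u$ with $\beta\ge2$ (see \cite{BN}), but not for (\ref{bnls}), whose solutions change sign. The work closest to ours is that of E.~Lenzmann and J.~Sok \cite{LS}, who use the Fourier rearrangement of \cite{BoL}. They prove the radial symmetry of ground states for all orders and dimensions, provided that $p$ is an even integer; they also treat the Moser--Trudinger nonlinearity, which is a series of even powers. This leaves out, for instance, the mass-critical exponent $p=14/3$ for (\ref{bnls}) in $\R^3$. The recent advances on clamped plates (see \cite{BuL,DSZ,Su}) compare $\Delta u$ with a single Lebesgue norm of $u$, whereas in (\ref{bnls}) two such norms compete.

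\medskip

In this paper we construct a symmetrization that remains effective beyond the first order. We decompose $\R^3$ into half-lines, one in each direction, all carrying the same share of the constraint. The restriction of $u$ to each half-line is then turned into a radial function with the same distribution of values. All these radial functions satisfy the constraint, and it remains to show that their average energy does not exceed $E(u)$.

Reduction to weighted lines, or needles, goes back to \cite{PW,GM,LoS}. Its version by optimal transport is due to Klartag \cite{Kl}, and needles going to infinity are used in \cite{CM}. These works deal with first order quantities. For second derivatives there is a difficulty: the energy of a radial function contains a term $2|u'|^2/r^2$ which comes from the directions transversal to the needle. We recover this term from the Gauss curvature of the surfaces orthogonal to the needles.

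\medskip

We denote by $\Xo$ the set of all $u\in L^2(\R^3,\R^n)$ such that $m|\wh u|^2$, $F(u)$ and $G(u)$ are integrable. Our hypotheses are the following.

\bigskip

\noindent
{\bf A1. } The symbol is not identically zero and has the form
$$
m(\xi)=\alpha|\xi|^3+\int_{(0,\infty)}\frac{|\xi|^3}{|\xi|^3+\sigma}\,d\mu(\sigma),
$$
where $\alpha\ge0$ and $\mu$ is a nonnegative measure with $\int(1+\sigma)^{-1}d\mu<\infty$.

\medskip

\noindent
{\bf A2. } $F,G:\R^n\to\R$ are Borel functions and $\la\ne0$. Either $F+\beta G\ge0$ for some $\beta\in\R$, or else $G\ge0$ and $F\ge0$ on the set $\{G=0\}$.

\bigskip

Condition {\bf A1} holds if $m(\xi)=f(|\xi|^3)$, where $f>0$ on $(0,\infty)$, $f(0+)=0$, and $f$ has a holomorphic extension to ${\mathbf C}\setminus(-\infty,0]$ which preserves the upper half-plane (\cite{SSV}, Theorem 6.2). Taking $f(z)=(z^{2/3}+k^2)^s-k^{2s}$, we see that it holds for
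\begin{equation}\label{symbols}
m(\xi)=(|\xi|^2+k^2)^s-k^{2s},\qquad k\ge0,\quad 0<s\le 3/2,
\end{equation}
and for sums of such symbols. In particular $|\xi|^{2s}$ is allowed up to the critical Sobolev order $s=3/2$.

\stmt{Theorem 1}{Assume {\bf A1} and {\bf A2}. Then every minimizer of $(\Po)$ in $\Xo$ is radially symmetric with respect to some point of $\R^3$.}

No regularity of the minimizer is assumed, and it need not satisfy an Euler--Lagrange equation. For the bilaplacian we obtain symmetry for all power nonlinearities.

\stmt{Theorem 2}{Let $2<p<\infty$. Every minimizer of the quotient $(\|\Delta u\|_2^2+\|u\|_2^2)/\|u\|_p^2$ in $H^2(\R^3,{\mathbf C})\setminus\{0\}$ is radially symmetric with respect to some point of $\R^3$.}

Up to a constant factor, these minimizers are the ground states of (\ref{bnls}). Up to a dilation, they are the optimizers of
$$
\|u\|_p\le C\,\|\Delta u\|_2^{\vartheta}\,\|u\|_2^{1-\vartheta},\qquad \vartheta=\frac{3(p-2)}{4p}.
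$$
Their existence is well known; see \cite{LS}.

Both theorems are proved in Section 2. Section 3 contains applications and discusses the hypotheses. We do not settle the case of arbitrary nonlinearities for $s>3/2$, nor the corresponding problems in the plane.

\section{Proofs}

Lemmas 3--6 are common to the two proofs. We first construct the needles. By Aleksandrov's theorem, the gradient of a convex function is differentiable almost everywhere, relative to its domain of definition. Its differential is the density of the absolutely continuous part of the distributional Hessian (\cite{Vi}, Theorems 14.1 and 14.25). This is the meaning of $D^2d$ below.

If $d$ is convex and $|\nabla d|=1$ a.e., we write $\nu=\nabla d$. Then $D^2d\,\nu=0$. We denote by $K$ the product of the two eigenvalues of $D^2d$ on $\nu^\perp$, and by $Z$ the set where $D^2d$ exists and $K>0$. The measure $d\om$ on $S^2$ has total mass $4\pi$.

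\stmt{Lemma 3}{Let $g\in L^1(\R^3)$ and $\int g\,dx=\la\ne0$. There are a convex function $d$ with $|\nabla d|=1$ a.e., points $x_\om\in\R^3$ and numbers $0\le a_\om\le b_\om$, measurable in $\om\in S^2$, with the following properties. For a.e.\ $\om$ and a.e.\ $\tau>0$, at the point $x_\om+\tau\om$ we have $\nu=\om$ and the eigenvalues of $D^2d$ on $\om^\perp$ are $1/(\tau+a_\om)$ and $1/(\tau+b_\om)$. Moreover, with the notation
$$
\rho_\om(\tau)=(\tau+a_\om)(\tau+b_\om),\qquad \ph_\om(\tau)=\ph(x_\om+\tau\om),
$$
we have
\begin{equation}\label{disint}
\int_Z\ph\,dx=\int_{S^2}\int_0^\infty\ph_\om\,\rho_\om\,d\tau\,d\om
\end{equation}
for every nonnegative or integrable $\ph$, and
\begin{equation}\label{balance}
4\pi\int_0^\infty g_\om\,\rho_\om\,d\tau=\la\qquad\mbox{for a.e. }\om .
\end{equation}}

{\it Proof. } We may suppose that $\la=1$. For $g\ge0$, the map $\nu$ is Brenier's transport \cite{Br} of $g\,dx$ onto the sphere. To allow changes of sign we use the finite dimensional argument of \cite{AHA}. Given distinct points $\om_1,\dots,\om_k\in S^2$ and $h\in\R^k$, put
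$$
d_h(x)=\max_j(x\cdot\om_j-h_j),\qquad \Psi(h)=\int_{\R^3}g\,(d_h-d_0)\,dx+\frac1k\sum_jh_j .
$$
The function $\Psi$ is $C^1$, with $\partial_j\Psi=\frac1k-\int_{\{\nabla d_h=\om_j\}}g\,dx$. It is unchanged if the same constant is added to all the $h_j$. When $\min_jh_j=0$ we have $|d_h-d_0|\le\min(2|x|,\max_jh_j)$, so the integral is $o(\max_jh_j)$ as $\max_jh_j\to\infty$. Hence $\Psi$ has a minimum point $h$. At this point
$$
\int g\,\psi(\nabla d_h)\,dx=\frac1k\sum_j\psi(\om_j)\qquad\mbox{for all }\psi\in C(S^2).
$$
Let $k\to\infty$ with equidistributed points. A subsequence of the convex $1$-Lipschitz functions $d_h-d_h(0)$ converges locally uniformly to a convex function $d$, and the gradients converge a.e. Thus $|\nu|=1$ a.e., and
\begin{equation}\label{push}
\mbox{the image of } g\,dx \mbox{ under } \nu \mbox{ is } d\om/4\pi .
\end{equation}

The map $\nu$ is continuous on its domain, so $|\nu|=1$ wherever it exists. Put $T_\tau x=x+\tau\nu(x)$ for $\tau>0$. The inequalities
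$$
d(x)+\nu(x)\cdot(x'-x)\le d(x')\le d(x)+|x'-x|
$$
are equalities at $x'=T_\tau x$. Therefore $d$ is differentiable there and $\nu(T_\tau x)=\nu(x)$. Let $\Omega$ be the set where $D^2d$ exists. By convexity $T_\tau$ does not decrease distances, so $T_\tau^{-1}(\R^3\setminus\Omega)$ is a null set. By Fubini's theorem and the chain rule, almost every $x\in\Omega$ has the following property: for a.e.\ $\tau>0$,
\begin{equation}\label{riccati}
T_\tau x\in\Omega\qquad\mbox{and}\qquad D^2d(T_\tau x)=D^2d(x)\,\big(I+\tau D^2d(x)\big)^{-1}.
\end{equation}
We call such points good.

The set $\Omega$ is a countable union of sets on which $\nu$ is Lipschitz, and the Jacobian of $\nu:\Omega\to S^2$ is $K$. With $\Omega_\om=\{x\in\Omega\;|\;\nu(x)=\om\}$, the coarea formula (\cite{Fe}, 3.1.8 and 3.2.22) reads
\begin{equation}\label{coarea}
\int_\Omega\ph K\,dx=\int_{S^2}\int_{\Omega_\om}\ph\,d{\mathcal H}^1\,d\om .
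\end{equation}
In particular, for $\om$ outside a null set $\mathcal N$, ${\mathcal H}^1$-almost every point of $\Omega_\om$ is good and lies in $Z$. If $x$ is good and $K(x)=0$, then $K=0$ a.e.\ on the half-line $\{T_\tau x\}$ by (\ref{riccati}), and so $\nu(x)\in\mathcal N$. Thus $\nu$ maps almost all of $\R^3\setminus Z$ into $\mathcal N$. Now (\ref{push}) and (\ref{coarea}) give
$$
\int_{\Omega_\om\cap Z}\frac gK\,d{\mathcal H}^1=\frac1{4\pi}\qquad\mbox{for a.e. }\om .
$$

Fix such an $\om\notin\mathcal N$. If $x\in\Omega_\om\cap Z$ and $x'\in\Omega_\om$, then $d$ is affine on $[x,x']$, so $x'-x\in\ker D^2d(x)=\R\om$. Hence $\Omega_\om$ lies on a line with direction $\om$. By (\ref{riccati}) it coincides, up to a null set, with an interval unbounded in the direction $\om$. Along this interval the inverse of $D^2d|_{\om^\perp}$ is affine with derivative $I$. This inverse is positive, so the interval has an endpoint $x_\om$. Let $a_\om\le b_\om$ be the limits of the eigenvalues of the inverse at $x_\om$. These data are measurable in $\om$, because the inner integrals in (\ref{coarea}) are. Since $1/K=\rho_\om$ on the half-line, (\ref{disint}) and (\ref{balance}) follow. \fin

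By a {\it needle of type} $(a,b)$, where $0\le a\le b$, we mean the half-line $(0,\infty)$ with the weight $\rho(\tau)=(\tau+a)(\tau+b)$. For a real function $w$ on this needle we set
$$
q_0(w)=\int_0^\infty\rho\,w^2\,d\tau,\qquad q_1(w)=\int_0^\infty\rho\,w'^2\,d\tau,\qquad q_2(w)=\int_0^\infty\rho\,w''^2+2w'^2\,d\tau .
$$
Functions on two needles are said to {\it correspond} if they are the same function of the volume $V=\int_0^\tau\rho$. We denote by $w^*$ the radial function on $\R^3$ whose profile, on the needle of type $(0,0)$, corresponds to $w$. Thus
\begin{equation}\label{equi}
\int_{\R^3}\Phi(w^*)\,dx=4\pi\int_0^\infty\Phi(w)\,\rho\,d\tau
\end{equation}
whenever one side makes sense. The same definition applies to vector-valued $w$. On the needle of type $(0,0)$ we have $4\pi q_1(w)=\|\nabla w^*\|_2^2$ and $4\pi q_2(w)=\|D^2w^*\|_2^2$.

If $u\in H^k(\R^3)$, then (\ref{disint}) and approximation by smooth functions show that $u_\om\in H^k_{loc}(0,\infty)$ for a.e.\ $\om$, and that its derivatives are given by the chain rule. The next inequality is the basis of the method. We write $(\cdot)^\perp$ for the projection onto $\nu^\perp$.

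\stmt{Lemma 4}{In the situation of Lemma 3, every real $u\in H^2(\R^3)$ satisfies
\begin{equation}\label{hess}
\int_{\R^3}|\Delta u|^2\,dx\ \ge\ \int_{S^2}q_2(u_\om)\,d\om+2\int_{\R^3}|(D^2u\,\nu)^\perp|^2\,dx .
\end{equation}}

For $d=|x|$ this compares $\Delta u$ with its radial part, as in the work on Rellich's inequality \cite{MOW}. The proof uses the divergence structure of the minors of a Hessian, in the manner of Reilly \cite{Re}.

\medskip

{\it Proof. } By density we may take $u\in C_c^\infty$. Let $\ph$ be smooth. We denote derivatives by subscripts and sum over repeated indices. Integrating by parts in $x_k$ and then in $x_n$, we get
$$
\int\epsilon_{ikl}\epsilon_{jmn}\,\ph_i\ph_j\,u_{km}u_{ln}
=-\int\epsilon_{ikl}\epsilon_{jmn}\,\ph_i\ph_{jk}\,u_mu_{ln}
=\int\epsilon_{ikl}\epsilon_{jmn}\,\ph_{in}\ph_{jk}\,u_mu_l ;
$$
the other terms vanish by antisymmetry. In terms of cofactor matrices this says that
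$$
\int(\cof D^2u)\nabla\ph\cdot\nabla\ph\,dx=\int(\cof D^2\ph)\nabla u\cdot\nabla u\,dx .
$$
We apply this to mollifications of $d$. Their Hessians are nonnegative and converge a.e.\ to $D^2d$, and $\cof D^2d=K\nu\otimes\nu$. Dominated convergence on the left and Fatou's lemma on the right give
\begin{equation}\label{cof}
\int(\cof D^2u)\nu\cdot\nu\,dx\ \ge\ \int K\,(\nabla u\cdot\nu)^2\,dx .
\end{equation}
If $S$ is a symmetric matrix and $S_0$ is its block on $\nu^\perp$, then $2(\cof S)\nu\cdot\nu=2\det S_0\le|S_0|^2$. Hence
$$
|S|^2\ge(S\nu\cdot\nu)^2+2|(S\nu)^\perp|^2+2(\cof S)\nu\cdot\nu .
$$
Take $S=D^2u$ and integrate. Since $\|D^2u\|_2=\|\Delta u\|_2$ and $K\rho_\om=1$, the result follows from (\ref{cof}) and (\ref{disint}). \fin

We must now pass from an arbitrary needle to the needle of type $(0,0)$. The first step is to make $a$ and $b$ equal.

\stmt{Lemma 5}{Let $w$ be a function on a needle of type $(a,b)$, and let $\tilde a^3=a^3+\frac32(b-a)a^2$. Let $\tilde w$ be the corresponding function on the needle of type $(\tilde a,\tilde a)$. Then $q_j(\tilde w)\le q_j(w)$ for $j=1,2$. The inequality is strict if $a<b$, $q_j(w)<\infty$ and $w$ is not constant.}

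{\it Proof. } Write $w=W(V)$. For $0\le e\le b-a$, define $A=A(V,e)>0$ by
$$
\frac{A^3}3+\frac{eA^2}2=V+\frac{\tilde a^3}3,
$$
and put $B=A+e$, $\rho=AB$. Then $dV=\rho\,dA$. This is a family of needles which joins the type $(\tilde a,\tilde a)$, for $e=0$, to the type $(a,b)$, for $e=b-a$. The first two derivatives of $W$ with respect to $A$ are $y=\rho W'$ and $y_1=\rho^2W''+(A+B)W'$, and
$$
q_1=\int_0^\infty y^2\,dV,\qquad q_2=\int_0^\infty y_1^2+\frac{2y^2}\rho\,dV .
$$
At fixed $V$ we have $\partial_eA=-A/(2B)$, $\partial_e\rho=e\rho/(2B^2)$ and $\partial_e(A+B)=e/B$. It follows that $\partial_e(y^2)=ey^2/B^2$ and $\partial_ey_1=eB^{-2}(y_1-y/B)$. Since $A\le B$,
$$
\partial_e\Big(y_1^2+\frac{2y^2}\rho\Big)=\frac e{B^2}\Big(2y_1^2-\frac{2yy_1}B+\frac{y^2}{AB}\Big)\ge\frac e{B^2}\Big(y_1^2+\Big(y_1-\frac yB\Big)^2\Big).
$$
Thus both integrands are nondecreasing in $e$, and strictly increasing where $W'\ne0$. \fin

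The following lemma will settle the cases of equality.

\stmt{Lemma 6}{In the situation of Lemma 3, let $f\in C^3(\R^3)$ be real and nonconstant. Suppose that $(\nabla f)^\perp=0$ a.e., that $\nabla f=0$ a.e.\ outside $Z$, and that $a_\om=b_\om$ for almost every $\om$ such that $f_\om$ is not constant. Then there are a point $c$ and a nonempty open set on which $\nabla f$ is parallel to $x-c$.}

{\it Proof. } Choose $x_1\in Z$ with $\nabla f(x_1)\ne0$. Near $x_1$ we have $\nu=\pm\nabla f/|\nabla f|$ a.e., and the sign is fixed because $\nu$ is continuous at $x_1$. Hence $d$ is $C^3$ and $K>0$ in a neighborhood of $x_1$. By (\ref{disint}) and the last hypothesis, the two nonzero eigenvalues of $D^2d$ are equal there. The level surfaces of $d$ are therefore umbilic, so they are pieces of spheres. Being parallel, they have a common center $c$. \fin

On a needle of type $(a,a)$ we shall use the variable $R=\tau+a\in(a,\infty)$, so that $\rho=R^2$. Functions on it are radial functions outside a ball of radius $a$. The operation $w\mapsto w^*$ closes this hole by the change of variable $r^3=R^3-a^3$. It may increase $q_2$ (see Remark 12). We show that it does not increase the energy of order $3/2$. We write $[v]^2=\int|\xi|^3|\wh v|^2\,d\xi$.

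\stmt{Lemma 7}{Let $w$ be a function on a needle of type $(a,a)$ with $q_0(w)+q_1(w)<\infty$. Let $W(R,t)$ be smooth for $R>a$, $t>0$, and assume that $q_1(W(\cdot,t_k)-w)\to0$ for some sequence $t_k\to0$. Then
$$
\frac1{4\pi}[w^*]^2\le\int_0^\infty q_1(\partial_tW)+q_2(W)\,dt .
$$}

{\it Proof. } If $L$ is a nonnegative self-adjoint operator and $Y(t)$ is a path in its Hilbert space, the spectral theorem gives
\begin{equation}\label{trace}
\|L^{1/4}Y(0)\|^2\le\int_0^\infty\|Y_t\|^2+\|L^{1/2}Y\|^2\,dt,
\end{equation}
with equality for $Y(t)=e^{-t\sqrt L}Y(0)$. If $a=0$, the lemma is (\ref{trace}) with $L=-\Delta$ and $Y=\nabla W^*$. Otherwise we rescale $R$ and $t$ so that $a=1$.

Let $L$ be the operator in $L^2((1,\infty),R^2dR)$ associated with the form
$$
\ell(y)=\int_1^\infty R^2y'^2+2y^2\,dR,
$$
with no condition at $R=1$. Put $z=R^{-3}$ and $\zeta=1-z=r^3/R^3$. With a function $y$ we associate the vector field $My=\zeta^{2/3}y(R)\,x/|x|$ on $\R^3$, where $|x|=r$. Then $\nabla w^*=Mw'$. By (\ref{trace}) for $Y=\partial_RW$, it suffices to prove that
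\begin{equation}\label{goal}
\frac1{4\pi}\int|\xi|\,|\wh{My}|^2\,d\xi\le\|L^{1/4}y\|^2 .
\end{equation}

{\it Step 1.} Let $\chi=\frac23(1-\zeta^2)$. Put $\|y\|_\chi^2=\int\chi y^2R^2\,dR$ and $\Qo(y)=\ell(\chi y,y)$, where $\ell(\cdot,\cdot)$ is the bilinear form of $\ell$. We claim that $\Qo\ge0$ and
\begin{equation}\label{two}
\frac1{4\pi}\|My\|_2^2\le\|y\|^2-\|y\|_\chi^2,\qquad \frac1{4\pi}\|\nabla My\|_2^2\le\ell(y)+\frac25\Qo(y).
\end{equation}
The first inequality holds because $\zeta^{4/3}\le\frac13+\frac23\zeta^2=1-\chi$. For the other two we may assume by density that $y$ vanishes for large $R$. Write $y=R\,h(z)$. We use the identity $R^2y'^2+2y^2=R^4(\partial_Rh)^2+\partial_R(R^3h^2)$, and the same identity in the variable $r$ for the function $\zeta^{2/3}y=r\zeta^{1/3}h$. After integration by parts this gives
\begin{align}
\ell(y)&=3\int_0^1h_z^2\,dz-h(1)^2,\label{ell}\\
\frac1{4\pi}\|\nabla My\|_2^2&=3\int_0^1\zeta^2\big((\zeta^{1/3}h)_z\big)^2dz=\int_0^13\zeta^{8/3}h_z^2-\frac43\zeta^{2/3}h^2\,dz,\label{ellM}\\
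\Qo(y)&=\int_0^12(1-\zeta^2)h_z^2+2h^2\,dz-\frac23h(1)^2 .\notag
\end{align}
Since $h(1)^2=\int_0^1h^2+2zhh_z\,dz\le\int_0^12h^2+z^2h_z^2\,dz$ and $z^2\le1-\zeta^2$, we have $\Qo\ge0$.

Next let $\Phi(z)=\frac45(1-\zeta^{5/3})+\frac45z-\frac13z^2$, so that $\frac{19}{15}h(1)^2=\int_0^1(\Phi h^2)_z\,dz$. Using $\zeta^{8/3}\le\zeta^2$, we obtain
$$
\ell(y)+\frac25\Qo(y)-\frac1{4\pi}\|\nabla My\|_2^2\ \ge\ \int_0^1\frac{19}5z(2-z)h_z^2-2\Phi\,hh_z+\frac23zh^2\,dz .
$$
The integrand is nonnegative if $(\Phi/z)^2\le\frac{38}{15}(2-z)$. From $\zeta^{5/3}\ge1-\frac53z+\frac59z^2$ we get $0\le\Phi/z\le\frac{32}{15}-\frac79z$. The inequality $(\frac{32}{15}-\frac79z)^2\le\frac{38}{15}(2-z)$ holds at $z=0$ and at $z=1$, hence on $[0,1]$ by convexity. This proves the claim.

\medskip

{\it Step 2.} We show that the gain in the first inequality of (\ref{two}) pays for the loss in the second. Since $L$ is injective, it is enough to prove (\ref{goal}) when the spectral support of $y$ is a compact subset of $(0,\infty)$. Then $Y=e^{-t\sqrt L}y$ and all its $t$-derivatives decay exponentially in the domain of $L$. Any such derivative $X$ satisfies $X_{tt}=LX$, and therefore
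$$
\frac12\frac{d^2}{dt^2}\|X\|_\chi^2=\|X_t\|_\chi^2+\Qo(X).
$$
Integrate this over $(0,\infty)$ against $t^2$ for $X=Y_t$, and against $t^4$ for $X=Y_{tt}$:
\begin{align}
\int\|Y_t\|_\chi^2&=\int t^2\|Y_{tt}\|_\chi^2+\int t^2\Qo(Y_t),\label{m1}\\
6\int t^2\|Y_{tt}\|_\chi^2&=\int t^4\|Y_{ttt}\|_\chi^2+\int t^4\Qo(Y_{tt}).\label{m2}
\end{align}
Hardy's inequality $\int t^{2k}|X_t|^2\ge(k-\frac12)^2\int t^{2k-2}|X|^2$ holds for any Hilbertian seminorm, in particular for $\|\cdot\|_\chi$ and for $\Qo^{1/2}$. Hence (\ref{m2}) gives $(6-\frac94)\int t^2\|Y_{tt}\|_\chi^2\ge\frac9{16}\int\Qo(Y)$. Then (\ref{m1}) gives
$$
\int_0^\infty\|Y_t\|_\chi^2\,dt\ge\Big(\frac3{20}+\frac14\Big)\int_0^\infty\Qo(Y)\,dt=\frac25\int_0^\infty\Qo(Y)\,dt .
$$
Together with (\ref{two}), this implies
$$
\frac1{4\pi}\int_0^\infty\|MY_t\|_2^2+\|\nabla MY\|_2^2\,dt\le\int_0^\infty\|Y_t\|^2+\ell(Y)\,dt=\|L^{1/4}y\|^2 .
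$$
Now (\ref{goal}) follows from (\ref{trace}), applied to $-\Delta$ and to the path $MY$. \fin

We can now state the substitute for the P\'olya--Szeg\H o inequality. Here $u_\om^*$ stands for $(u_\om)^*$; it depends linearly on $u$.

\stmt{Proposition 8}{Assume {\bf A1} and fix a decomposition as in Lemma 3. If $u\in L^2(\R^3,\R^n)$ and $m|\wh u|^2$ is integrable, then
\begin{equation}\label{PS}
\frac1{4\pi}\int_{S^2}\int_{\R^3}m\,|\wh{u_\om^*}|^2\,d\xi\,d\om\le\int_{\R^3}m\,|\wh u|^2\,d\xi .
\end{equation}
If equality holds, then $u$ is radial with respect to a point $c$ which depends only on $d$.}

{\it Proof. } We may treat each component separately, so let $n=1$ and $u\ne0$. Suppose first that $m(\xi)=|\xi|^3$, and put $U(\cdot,t)=e^{-t\sqrt{-\Delta}}u$. Since $U(\cdot,t)\to u$ in $H^1$, there is a sequence $t_k\to0$ such that $q_1(U_\om(\cdot,t_k)-u_\om)\to0$ for a.e.\ $\om$. Using in turn Plancherel's theorem, (\ref{disint}) with Lemma 4, Lemma 5 and Lemma 7, we get
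\begin{align*}
[u]^2&=\int_0^\infty\|\nabla\partial_tU\|_2^2+\|\Delta U\|_2^2\,dt
\ \ge\ \int_{S^2}\int_0^\infty q_1(\partial_tU_\om)+q_2(U_\om)\,dt\,d\om\\
&\ge\int_{S^2}\int_0^\infty q_1(\partial_t\tilde U_\om)+q_2(\tilde U_\om)\,dt\,d\om
\ \ge\ \frac1{4\pi}\int_{S^2}[u_\om^*]^2\,d\om .
\end{align*}
If equality holds, then for a.e.\ $t>0$ the function $f=\partial_tU(\cdot,t)$ satisfies
$$
\|\nabla f\|_2^2=\int_{S^2}q_1(f_\om)\,d\om=\int_{S^2}q_1(\tilde f_\om)\,d\om .
$$
By (\ref{disint}) and Lemma 5, $f$ fulfils the hypotheses of Lemma 6. As $f$ is real analytic, $(x-c)\times\nabla f$ vanishes identically, so $f$ is radial with respect to $c$. The same holds for $u$, since $\wh f=-|\xi|e^{-t|\xi|}\wh u$. Moreover $\nabla f\ne0$ a.e. Hence $\nu$ is parallel to $x-c$ a.e., and this determines $c$.

For the general case fix $\sigma>0$, and note that
$$
N_\sigma(u):=\int\frac{|\xi|^3}{|\xi|^3+\sigma}|\wh u|^2\,d\xi=\min_{v\in H^{3/2}}\Big(\|u-v\|_2^2+\frac1\sigma[v]^2\Big).
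$$
The minimum is attained for $\wh v=\sigma(|\xi|^3+\sigma)^{-1}\wh u$. With this $v$ we have
$$
N_\sigma(u_\om^*)\le\|(u-v)_\om^*\|_2^2+\frac1\sigma[v_\om^*]^2 .
$$
By (\ref{disint}), (\ref{equi}) and the first case, the mean of the right-hand side over $S^2$ is at most $N_\sigma(u)$. If equality holds, then $v$, and hence $u$, is radial with respect to $c$. It remains to integrate with respect to $\mu$ and to add the term $\alpha|\xi|^3$. \fin

{\it Proof of Theorem 1. } Let $u$ be a minimizer and apply Lemma 3 to $g=G(u)$. By (\ref{disint}), (\ref{balance}), (\ref{equi}) and (\ref{PS}), for a.e.\ $\om$ the function $u_\om^*$ belongs to $\Xo$ and satisfies the constraint. Hence $E(u_\om^*)\ge E(u)$.

From (\ref{disint}) and (\ref{balance}) we also get $\int_{\R^3\setminus Z}G(u)\,dx=0$. In both cases of {\bf A2} this implies $\int_{\R^3\setminus Z}F(u)\,dx\ge0$. Therefore
$$
\frac1{4\pi}\int_{S^2}\int_{\R^3}F(u_\om^*)\,dx\,d\om=\int_ZF(u)\,dx\le\int_{\R^3}F(u)\,dx .
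$$
Consequently equality holds in (\ref{PS}), and $u$ is radial. \fin

For the bilaplacian we shall close the hole only for optimal profiles. Fix $p>2$. For $a\ge0$, define on the needle of type $(a,a)$
$$
I(a)=\inf\Big\{q_2(w)+q_0(w)\;\Big|\;\int_a^\infty|w|^pR^2\,dR=1\Big\}.
$$

\stmt{Lemma 9}{We have $I(a)\ge I(0)$ for all $a>0$.}

{\it Proof. } {\it Step 1. Reduction to an inequality for minimizers.} The quantity $q_2(w)+q_0(w)$ controls the norm of $Rw$ in $H^2(a,\infty)$ and that of $w'$ in $L^2(a,\infty)$, uniformly in $a$. So a bound on it gives $|w|\le C/(1+R)$. It follows by weak compactness that $I(a)$ is attained and that $\liminf_{a\to0}I(a)\ge I(0)$. Dilations show that $I$ is continuous on $(0,\infty)$. It is therefore enough to prove, for each $a>0$, that $I(a')<I(a)$ for $a'<a$ close to $a$. Indeed, the minimum of $I$ on any interval $[\varepsilon,a]$ is then attained at $\varepsilon$.

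Let $w$ be a minimizer for $I(a)$. After multiplication by a constant, it satisfies
\begin{equation}\label{ode}
\Delta^2w=f(w)\quad\mbox{on }(a,\infty),\qquad w''(a)=0,\qquad(\Delta w)'(a)=0,
\end{equation}
where $\Delta=\partial_R^2+\frac2R\partial_R$ and $f(t)=|t|^{p-2}t-t$. The equation can be written as $(Rw)''''+Rw=|w|^{p-2}Rw$. Since $w\to0$ and the limiting equation has no purely imaginary characteristic root, $w$ and its first four derivatives decay exponentially.

We put $R=az$ and $z=e^\te$, and denote $d/d\te$ by a dot. Let $h=w'/R$ and $h_0=w'(a)/a$. Then
$$
\dot w=R^2h,\qquad w''=h+\dot h,\qquad\Delta w=3h+\dot h .
$$
Write $w=W(V)$, and vary $a$ while keeping $W$ fixed. The integrals of $w^2$ and $|w|^p$ do not change, while
$$
q_2=\int_0^\infty(R^4W''+2RW')^2+2R^2W'^2\,dV,\qquad R^3=a^3+3V .
$$
The derivative of $q_2$ with respect to $a^3/3$ is
$$
\int_0^\infty8w''^2-12w''h+4h^2\,d\te=\int_0^\infty8\dot h^2+4h\dot h\,d\te=8\int_0^\infty\dot h^2\,d\te-2h_0^2 .
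$$
We have to show that this is positive. Suppose it is not. Then $h_0\ne0$. With $H=h/h_0$ and $\psi=-\dot H$, we have
\begin{equation}\label{contra}
J:=\int_0^\infty\psi^2\,d\te\le\frac14,\qquad\int_0^\infty\psi\,d\te=1 .
\end{equation}
Thus $\psi$ is spread over a long interval. We shall see that the equation forbids this, by estimating $J_1:=\int_0^\infty z\psi^2\,d\te$ from both sides.

\medskip

{\it Step 2. An upper bound for $J_1$.} The conditions in (\ref{ode}) read
$$
\dddot h+4\ddot h+3\dot h=R^2f(w),\qquad H(0)=1,\quad\dot H(0)=-1,\quad\ddot H(0)=3 .
$$
Let $P(t)=|t|^p/p-t^2/2$. Multiplying the equation by $h$ and integrating from $\te$ to $\infty$, we get
\begin{equation}\label{poh}
\frac{P(w)}{h_0^2}=H\ddot H-\frac12\dot H^2+4H\dot H+\frac32H^2+4\int_\te^\infty\dot H^2 .
\end{equation}
The right-hand side equals $4J$ at $\te=0$, and is at most $4J$ at any zero of $H$. The maximum $M$ of $|w|$ is attained at one of these points. Moreover $P(t)$ increases with $|t|$ where it is positive. Hence
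\begin{equation}\label{maxP}
0<P(M)=\max P(w)=4Jh_0^2\le h_0^2 .
\end{equation}

Multiply (\ref{poh}) by $e^\te$, respectively by $e^{2\te}$, and integrate by parts over $(0,\infty)$. This gives
\begin{align}
\frac1{h_0^2}\int_1^\infty P(w)\,dz&=\frac52J_1-\frac12-4J,\label{mom1}\\
2\int_a^\infty R\,P(w)\,dR&=\int_a^\infty Rw''^2\,dR+a^2h_0^2(1-4J).\notag
\end{align}
On the other hand, multiply $(Rw)''''=Rf(w)$ by $w$ and integrate. At $R=a$ we have $(Rw)''=2ah_0$ and $(Rw)'''=2h_0$, so that
$$
\int_a^\infty R\,wf(w)\,dR=\int_a^\infty Rw''^2\,dR+a^2h_0^2-2h_0w(a).
$$
Subtracting the last two identities and using (\ref{maxP}), we find
\begin{equation}\label{nehari}
\frac{p-2}p\int_a^\infty R|w|^p\,dR\le2|h_0|M+a^2P(M).
\end{equation}

We introduce the numbers
$$
\Lambda=\frac{Mf(M)}{P(M)}>2,\qquad\gamma=\frac{a^2f(M)}{|h_0|},\qquad z_1=e^{\te_1}=\Big(1+\frac1\gamma\Big)^{1/2},
$$
and the function $\eta=\max(P(w),0)/h_0^2$. Since $P(t)/|t|^p$ increases with $|t|$, (\ref{maxP}) gives $0\le\eta\le|w|^p/M^p\le1$. Also $\frac{p-2}pM^p=Mf(M)-2P(M)$. Thus (\ref{nehari}) implies
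$$
1+2\int_1^\infty z\eta\,dz\le\frac\Lambda{\Lambda-2}\Big(1+\frac4\gamma\Big)=\frac\Lambda{\Lambda-2}(4z_1^2-3).
$$
For $0\le\eta\le1$ we have $(1+\int_1^\infty\eta\,dz)^2\le1+2\int_1^\infty z\eta\,dz$. Inserting this in (\ref{mom1}) and using $4J\le1$, we obtain
\begin{equation}\label{upper}
J_1\le\frac15+\frac25\Big(\frac\Lambda{\Lambda-2}(4z_1^2-3)\Big)^{1/2}\le2z_1\Big(\frac1{75}+\frac4{25}\,\frac\Lambda{\Lambda-2}\Big)^{1/2}.
\end{equation}
The last step is the Cauchy--Schwarz inequality in $\R^2$.

\medskip

{\it Step 3. The interval $(0,\te_1)$.} We have $|f(w)|\le f(M)$. Indeed, $f$ is increasing on $[1,\infty)$, and $P(M)>0$ gives $f(M)>(p-2)/2$. On $(0,1]$ we have $|f(t)|\le(p-2)\,t\log(1/t)<(p-2)/2$.

By (\ref{ode}), $R^2(\Delta w)'$ is the integral of $R^2f(w)$ from $a$ to $R$. Hence $|\dot\psi+3\psi|\le\frac\gamma3z^2(1-z^{-3})$. Since $\psi(0)=1$, one more integration yields
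$$
|\psi-z^{-3}|\le\frac\gamma{15}z^2(1-z^{-3}).
$$
As $|z^{-3}-\frac14|(1-z^{-3})\le\frac14$, it follows that
$$
\psi^2-\frac\psi2\ \ge\ z^{-6}-\frac{z^{-3}}2-2\Big|z^{-3}-\frac14\Big|\,|\psi-z^{-3}|\ \ge\ z^{-6}-\frac{z^{-3}}2-\frac{\gamma z^2}{30}.
$$
Consequently
\begin{equation}\label{early}
\int_0^{\te_1}\psi^2-\frac\psi2\,d\te\ \ge\ \frac{z_1^{-3}-z_1^{-6}}6-\frac{\gamma(z_1^2-1)}{60}\ \ge\ -\frac1{60}.
\end{equation}

{\it Step 4. We have $\Lambda\ge27$.} Let $l\ge0$. From (\ref{contra}), (\ref{early}) and $\psi^2-\psi/2\ge-1/16$ we get
$$
\frac14-\frac{1-H(\te_1+l)}2\ \ge\ \int_0^{\te_1+l}\psi^2-\frac\psi2\,d\te\ \ge\ -\frac1{60}-\frac l{16}.
$$
In other words $H(\te_1+l)\ge(l_*-l)/8$, where $l_*=56/15$. Since $\dot w=h_0R^2H$,
$$
2M\ge|h_0|a^2z_1^2\int_0^{l_*}e^{2l}\,\frac{l_*-l}8\,dl=|h_0|a^2z_1^2\,\frac{e^{2l_*}-1-2l_*}{32}\ge54\,|h_0|a^2z_1^2 .
$$
Here we used $e^{112/15}>1740$. Now $a^2z_1^2\ge a^2/\gamma=|h_0|/f(M)$. Hence $Mf(M)\ge27h_0^2\ge27P(M)$, as claimed. By (\ref{upper}),
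\begin{equation}\label{upper2}
J_1\le2z_1\Big(\frac1{75}+\frac{108}{625}\Big)^{1/2}<0.87\,z_1 .
\end{equation}

{\it Step 5. Conclusion.} Let $k=1+z/(13z_1)$. We use (\ref{early}) on $(0,\te_1)$ and the bound $k\psi^2-\psi/2\ge-1/(16k)$ on $(\te_1,\infty)$. With (\ref{contra}), this gives
$$
\frac14+\frac{J_1}{13z_1}-\frac12\ \ge\ \int_0^\infty k\psi^2-\frac\psi2\,d\te\ \ge\ -\frac1{60}-\frac{\log14}{16}.
$$
Since $\log14<2.64$, we obtain $J_1>0.88\,z_1$. This contradicts (\ref{upper2}). \fin

{\it Proof of Theorem 2. } If $u=u_1+iu_2$, Minkowski's inequality in $L^{p/2}$ gives $\|u\|_p^2\le\|u_1\|_p^2+\|u_2\|_p^2$. So if $u$ is a minimizer, each nonzero $u_j$ is a minimizer, and $u_1^2$, $u_2^2$ are proportional. A nonzero function in $L^1$ has at most one center of radial symmetry. It therefore suffices to consider a real minimizer $u$.

Normalize $u$ by $\int|u|^p\,dx=4\pi$. It is bounded, and a multiple of it solves (\ref{bnls}). By elliptic regularity $u\in C^5(\R^3)$. Apply Lemma 3 to $g=|u|^p$. By (\ref{disint}) and (\ref{balance}), $u=0$ a.e.\ outside $Z$, and $\int|u_\om|^p\rho_\om\,d\tau=1$ for a.e.\ $\om$.

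Comparison with radial functions gives the first inequality below, and Lemma 4 gives the second:
$$
4\pi I(0)\ \ge\ \|\Delta u\|_2^2+\|u\|_2^2\ \ge\ \int_{S^2}q_2(u_\om)+q_0(u_\om)\,d\om+2\int_{\R^3}|(D^2u\,\nu)^\perp|^2\,dx .
$$
On the other hand, Lemmas 5 and 9 show that for a.e.\ $\om$
$$
q_2(u_\om)+q_0(u_\om)\ge q_2(\tilde u_\om)+q_0(\tilde u_\om)\ge I(\tilde a_\om)\ge I(0).
$$
Hence equality holds throughout. In particular $a_\om=b_\om$ for a.e.\ $\om$, and $(D^2u\,\nu)^\perp=0$ a.e. The latter means that $(\nabla u)^\perp$ is constant along almost every needle. It is square integrable for the weight $\rho_\om$, so it vanishes. Also $\nabla u=0$ a.e.\ outside $Z$.

By Lemma 6 there is a point $c$ such that each component $v$ of $(x-c)\times\nabla u$ vanishes on a nonempty open set. Differentiating the equation along the rotations about $c$, we get $|\Delta^2v|\le C|v|$. By Protter's theorem \cite{Pr}, a $C^4$ solution of this inequality in a connected open set is identically zero if it vanishes on an open subset. Thus $v\equiv0$, and $u$ is radial with respect to $c$. \fin

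\section{Remarks and examples}

\noindent
{\bf Example 10. } i) Let $1<s\le3/2$ and $2<p<6/(3-2s)$, with no upper bound if $s=3/2$. After a dilation, any optimizer of the inequality
$$
\|u\|_p\le C\,\|(-\Delta)^{s/2}u\|_2^{\vartheta}\,\|u\|_2^{1-\vartheta},\qquad\vartheta=\frac{3(p-2)}{2sp},
$$
solves $(\Po)$ with $F=|u|^2$ and $G=|u|^p$. By Theorem 1 it is radial. For even integers $p$ this is Theorem 2 of \cite{LS}.

\medskip

ii) The constraint $G=|u_1|^2+\dots+|u_n|^2$ satisfies {\bf A2} together with any Borel function $F$ such that $F(0)=0$. Thus, for $s\le3/2$, the energy minimizers with prescribed total mass of the system $i\partial_tu=(-\Delta)^su+\frac12\nabla F(u)$ are radial whenever they exist. The couplings may have any signs.

\bigskip

\noindent
{\bf Remark 11. } For $m(\xi)=|\xi|^{2s}$ with $s\le3/2$, Theorem 1 extends to $\R^N$, $N\ge4$, by slicing. Write $x=(x',x'')\in\R^3\times\R^{N-3}$ and apply Lemma 3 to $g(x')=\int G(u(x',x''))\,dx''$. Define $u_\om^*$ by acting on the variable $x'$ alone. This operation commutes with the Fourier transform in $x''$. For fixed $\xi''$ we may apply Proposition 8 to the symbol (\ref{symbols}) with $k=|\xi''|$, and (\ref{disint}) to the constant $k^{2s}$. As above, it follows that a minimizer is radial in $x'$ with respect to some point.

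The subspace $\R^3$ is arbitrary. So the group of isometries preserving $u$ contains a reflection in every direction. This group is compact because $0\ne u\in L^2$, hence it has a fixed point. Then $u$ is radial with respect to that point.

\bigskip

\noindent
{\bf Remark 12. } The proof of Theorem 1 does not extend as it stands to $s=2$. On the needle of type $(1,1)$, with $w'=R\,h(z)$, formulas (\ref{ell}) and (\ref{ellM}) give
$$
q_2(w)-\frac1{4\pi}\|\Delta w^*\|_2^2=\int_0^13(1-\zeta^{8/3})h_z^2+\frac43\zeta^{2/3}h^2\,dz-h(1)^2 .
$$
For $h=\max(0,1+\varepsilon\log z)$, the right-hand side tends to $-1/5$ as $\varepsilon\to0$. So closing the hole can increase the biharmonic energy of a single needle. These profiles have $w'/R$ nearly constant over many scales. Lemma 9 excludes this behavior for optimal profiles, and it is there that the power nonlinearity is used in an essential way. We do not know whether the averaged inequality (\ref{PS}) holds for $m(\xi)=|\xi|^4$.

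\bigskip

\noindent
{\bf Remark 13. } Some condition on the symbol is necessary. Lenzmann and Weth \cite{LW} showed that in $\R^3$ the ground states of $(\Delta+1)^2u+\varepsilon u=|u|^{p-2}u$ are not radial if $2<p<4$ and $\varepsilon>0$ is small. Neither can one allow two constraints in Theorem 1: as in Example 6 of \cite{Ma}, one may take two uncoupled copies of a problem and translate them independently. Finally, Lemma 4 needs two directions transversal to each needle. This is why the method gives no information in the plane.

\end{document}
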